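\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fac}{\operatorname{Fac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Bernoulli splittings, homoclinic points, max-min theorems]{Bernoulli splittings, homoclinic points in the Fourier algebra, and max-min theorems for algebraic actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hayes proved that every algebraic action has a largest invariant subgroup which is weakly contained in a Bernoulli shift. He showed that this is the whole group for balanced actions $X_f$ with $f$ injective, and for actions with dense square summable homoclinic group. We prove, over any countably infinite group, that the product of $X_f$ with a Bernoulli shift is \emph{isomorphic} to a Bernoulli shift as soon as $f$ has an inverse in noncommutative $L^1$. The exponent $1$ is optimal. We also extend the theorem on homoclinic points, including complete positive entropy, from $\ell^2$ to the Fourier algebra. Finally, we show that the max-min theorem becomes false if weak containment is replaced by being a factor, or if its clause ``in the presence'' is removed. One of the examples is an algebraic action of an abelian group which has completely positive entropy and is not Bernoulli.
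\end{abstract}

\maketitle

\textbf{Keywords:} Algebraic actions, Bernoulli shifts, weak containment, homoclinic points.

\textbf{MSC:} 37A15, 37A35, 22D40, 22D25

\tableofcontents

\section{Introduction}

Throughout, $G$ is a countably infinite discrete group. By an \emph{algebraic action} we mean an action $G\actson X$ by continuous automorphisms of a compact, metrizable, abelian group, which always carries its Haar measure $m_X$. We are concerned with how closely such actions resemble Bernoulli shifts. Let $B$ be the Bernoulli shift $[0,1]^G$ with product Lebesgue measure. For probability measure-preserving actions, $\cong$ denotes isomorphism and $\prec$ denotes weak containment.

Our starting point is the max-min theorem of Hayes \cite[Theorem 1.1]{HayesMax}. It provides a largest closed, invariant subgroup $W(X)\leq X$ with $W(X)\prec B$. This is also the smallest closed, invariant subgroup $Y$ with the following property: if $Z\prec B$, then every equivariant map $Z\to X/Y$ \emph{which lifts equivariantly to $X$} is almost surely constant. The lifting requirement is what Hayes expresses by the words ``in the presence of $X$''. He proves that $W(X)=X$ for balanced actions with injective convolution operator, and for actions with dense square summable homoclinic group \cite[Theorems 1.2 and 1.3]{HayesMax}. By later work of Austin, Bowen and Shriver \cite{ABS}, $W(X)$ can be a proper subgroup even if $X$ has completely positive sofic entropy.

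These results raise three questions. Can weak containment be improved to a factor map? Can the lifting requirement be dropped? Is square summability the true threshold? We give positive results in each direction, and examples which show where they stop.

For $f\in M_{m,n}(\Z(G))$, let $X_f=\{x\in(\T^n)^G:xf^*=0\}$ be the dual of $\Z(G)^{\oplus n}/\Z(G)^{\oplus m}f$. Let $\mu_f$ be the spectral measure of $(ff^*)^{1/2}$ with respect to the von Neumann trace. When $m=n$ the action is called \emph{balanced}, and then $f$ is injective on $\ell^2(G)^{\oplus n}$ exactly when $\mu_f(\{0\})=0$.

\begin{thm}\label{T:main}
Let $f\in M_{m,n}(\Z(G))$, and let $G\actson X$ be any algebraic action which contains $X_f$ as a closed, invariant subgroup.
\begin{enumerate}[(i)]
\item If $\mu_f(\{0\})=0$, then $X\prec (X/X_f)\times B$, and $W(X)$ is the full preimage of $W(X/X_f)$.
\item Suppose that $\int t^{-1}\,d\mu_f(t)<\infty$, or more generally that
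\begin{equation}\label{E:hyp}
\int_0^1\left(\frac{\mu_f([0,t])}{t}\right)^2\frac{dt}{t}<\infty.
\end{equation}
Then $X\times B\cong (X/X_f)\times B$. In particular
\[X_f\times B\cong B,\]
so $X_f$ is a factor of a Bernoulli shift. If $G$ is amenable, then $X_f$ is isomorphic to a Bernoulli shift.
\end{enumerate}
\end{thm}

The case $X=X_f$, $m=n$ of (i) is \cite[Theorem 1.2]{HayesMax}. In general, (i) says that dividing by $X_f$ creates no lifting obstruction. For instance, the lifting requirement can be dropped if $W(X)=X_f$.

The exponent in (ii) cannot be lowered. If $G$ has an element of infinite order, then there is an $f$ with $\int t^{-p}\,d\mu_f<\infty$ for all $p<1$ such that $X_f$ is not even mixing (Proposition \ref{P:sharp}). For comparison, a square matrix $f$ has an $\ell^2$ formal inverse exactly when $\int t^{-2}\,d\mu_f<\infty$. Even under that stronger hypothesis, the general results we know of give only weak containment and complete positive entropy \cite{HayesWE,HayesMax}.

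Factor maps were known in special cases. For $\Z^d$, Rudolph and Schmidt \cite{RS} showed that algebraic actions with completely positive entropy are Bernoulli. Hayes \cite{HayesHarm} proved that $X_f$ is a factor of a Bernoulli shift for lopsided elements and harmonic models whose support is positive for an invariant partial order. For harmonic models he also assumes growth of degree at least $5$. Lind and Schmidt \cite{LSNew}, and Li and Liu \cite{LiLiu}, obtained isomorphisms with Bernoulli shifts for lopsided elements, again under order hypotheses. The following corollary needs no order, and growth of degree $3$ is enough.

\begin{cor}\label{C:examples}
Let $f\in\Z(G)$. Then $X_f\times B\cong B$, and $X_f$ is Bernoulli if $G$ is amenable, in each of these cases:
\begin{enumerate}[(i)]
\item $G\actson X_f$ is expansive, as happens when $f(1)>\sum_{g\ne1}|f(g)|$;
\item $f(1)=\sum_{g\neq1}|f(g)|$, and the group generated by the support of $f$ is not finite, virtually $\Z$, or virtually $\Z^2$.
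\end{enumerate}
\end{cor}

We turn to general algebraic actions. Let $A(G)=\ell^2(G)*\ell^2(G)$ be the Fourier algebra. Let $\Delta^A(X)$ be the set of $x\in X$ such that, for every character $\chi\colon X\to\T$, the function $g\mapsto\chi(g^{-1}x)$ lifts to a real-valued element of $A(G)$. This is an invariant subgroup. Since $\ell^2(G)\subseteq A(G)\subseteq c_0(G)$, it lies between the square summable homoclinic group $\Delta^{(2)}(X)$ of Chung and Li \cite{ChungLi} and the full homoclinic group. By a \emph{Bernoulli factor measure} on $X$ we mean the law of an equivariant measurable map $B\to X$.

\begin{thm}\label{T:homoclinic}
Let $G\actson X$ be an algebraic action.
\begin{enumerate}[(i)]
\item There is a largest closed, invariant subgroup $\Fac(X)$ whose Haar measure is a weak$^*$ limit of Bernoulli factor measures carried by that subgroup. It is also the smallest closed, invariant subgroup modulo which every equivariant map $B\to X$ is almost surely constant.
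\item We have $\overline{\Delta^A(X)}\leq\Fac(X)\leq W(X)$.
\item If $\Delta^A(X)$ is dense, then $X\prec B$. If moreover $G$ is sofic, then $X$ has completely positive entropy in the presence, for every sofic approximation.
\end{enumerate}
\end{thm}

Part (i) follows formally from a lemma of Hayes, and the new content is (ii). Part (iii) was proved in \cite[Theorem 1.3]{HayesMax} with $\Delta^{(2)}$ in place of $\Delta^A$. The improvement is strict, since $\Delta^A(X)$ can be dense while $\Delta^{(2)}(X)=0$ (Proposition \ref{P:strict}). On the other hand, one cannot use $\ell^p$ for any $p>2$, as Hayes expected (Proposition \ref{P:sharp}).

The construction in \cite{HayesMax} convolves independent integer variables with a homoclinic point, which is why it needs square summability. We use dependent integer variables instead. They are produced by rounding infinitely many times, with each round correcting the part of the previous error that the convolution cannot tolerate.

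In view of these theorems one would like to replace weak containment by factor maps for all actions with dense homoclinic group, and to remove the lifting requirement altogether. Both statements are false.

\begin{thm}\label{T:limits}
\leavevmode
\begin{enumerate}[(i)]
\item Suppose that $G$ contains $\bigoplus_{\N}\Z/p\Z$ for some prime $p$. Then there are a finite abelian group $V$ and a closed, invariant subgroup $X\leq V^G$ in which the finitely supported points are dense, but which is not a factor of a Bernoulli shift. Among the closed, invariant subgroups of $X$ which are factors of Bernoulli shifts there is no largest one. If $G$ is sofic, then $X$ has completely positive entropy.
\item There are an infinite group $G$ and an algebraic action $G\actson X$ such that $X/W(X)$ is a nontrivial factor of a Bernoulli shift.
\end{enumerate}
\end{thm}

Whether every algebraic action of an amenable group with completely positive entropy is Bernoulli is recorded as an open problem in \cite[Section 1]{HayesHarm}. Part (i) gives a negative answer, both for the abelian group $\bigoplus_\N\Z/p\Z$ and for the finitely generated group $(\Z/p\Z)\wr\Z$.

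We leave two points open. For nonamenable $G$, we do not prove that $X_f$ itself is Bernoulli in Theorem \ref{T:main} (ii). Nor do we know whether \eqref{E:hyp} can be relaxed to $\mu_f([0,t])=o(t)$.

The paper is organized as follows. Section \ref{S:round} develops the rounding procedure. In Section \ref{S:split} we prove Theorem \ref{T:main} and Corollary \ref{C:examples}. Section \ref{S:homoclinic} contains the proof of Theorem \ref{T:homoclinic} and the examples concerning exponents. Theorem \ref{T:limits} is proved in Section \ref{S:limits}.

\subsection{Notational Conventions}
We write $\T=\R/\Z$, and $q$ denotes coordinatewise reduction modulo $1$. The group acts on functions by $(gx)(h)=x(g^{-1}h)$. Vectors are rows, and juxtaposition is convolution: $(xa)(g)=\sum_hx(h)a(h^{-1}g)$. For a real matrix-valued function $a$, set $a^*(g)=a(g^{-1})^{T}$ and $\|a\|_2^2=\sum_{i,j,g}a_{ij}(g)^2$. An element $\alpha\in\Z(G)^{\oplus n}$ defines the character $x\mapsto(x\alpha^*)(1)$ of $(\T^n)^G$.

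The group von Neumann algebra $L(G)\subseteq \ell^2(G)$ acts by left convolution. On $M_m(L(G))$ we use the trace $\Tr(a)=\sum_ia_{ii}(1)$, so that $\|a\|_2^2=\Tr(aa^*)$. Taking Fourier coefficients identifies the space $L^1(L(G),\Tr)$ of integrable affiliated operators with $A(G)$, and $|\xi(g)|\leq\Tr(|\xi|)$; see \cite{Eymard}. An operator is \emph{real} if its coefficients are real, or equivalently if it commutes with complex conjugation. Spectral projections of real self-adjoint operators are real, and so are joins of real projections.

Every Bernoulli shift with a standard base is a factor of $B$, and is isomorphic to $B$ if the base is atomless. Weak containment is transitive and respects products, and factors are weakly contained. If an invariant measure on a compact metrizable $G$-space is a weak$^*$ limit of laws of equivariant maps defined on $Z$, then the resulting action is weakly contained in $Z$. The converse holds for measures on a full shift with compact metrizable alphabet; see \cite{AW}. For a measure $\nu$ on $X$, we write $\nu^*$ for its image under $x\mapsto -x$.

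\section{Extending Convolution by Rounding}\label{S:round}

For a random function $v\colon G\to\R^m$, not necessarily with invariant law, put
\[\nn{v}=\sup_{g,i}\|v(g)_i\|_{L^2}.\]
Call a random function $w$ a \emph{noise of level $\delta$} if the variables $w(g)_i$ are pairwise orthogonal in $L^2$ and $\nn w^2\leq\delta$. In that case, for $a\in M_{m,n}(\ell^2(G,\R))$, the series defining $(wa)(g)$ converges unconditionally in $L^2$. Moreover,
\begin{equation}\label{E:noise}
\nn{wa}^2\leq\delta\|a\|_2^2,\qquad (wa)b=w(ab)\quad\text{for finitely supported }b.
\end{equation}
For independent coordinates this is the extension of convolution in \cite[Section 3]{HayesMax}.

The next lemma iterates randomized rounding, in the sense of Raghavan and Thompson \cite{RT}. Feeding back a filtered rounding error is analogous to noise shaping in sigma-delta quantization.

\begin{lem}\label{L:round}
Let $K\geq0$, and let $(p_k)_{k\geq K}$ be real projections in $M_m(L(G))$ with $\Tr(p_k)\leq2^{-k-2}$. Let $v_K\colon G\to\R^m$ be random with $\nn{v_K}\leq2^{-K}$. Let the variables $U_k(g)_i$ be uniform on $[0,1)$, independent of each other and of $v_K$. For $k\geq K$ set
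\[z_k(g)_i=\lfloor v_k(g)_i+U_k(g)_i\rfloor,\qquad w_k=v_k-z_k,\qquad v_{k+1}=w_kp_k.\]
\begin{enumerate}[(a)]
\item The recursion is well defined, $\nn{v_k}\leq2^{-k}$, and $w_k$ is a noise of level $2^{-k}$.
\item If $\xi_k\in M_{m,n}(\ell^2(G,\R))$ and $\Sigma=\sum_{k\geq K}2^{-k}\|\xi_k\|_2^2$ is finite, then $\sum_{k\geq K}w_k\xi_k$ converges for $\nn{\cdot}$, and its norm is at most $\Sigma^{1/2}$.
\item Almost surely, $v_K-\sum_{k\geq K}w_k(1-p_k)$ takes values in $\Z^m$.
\end{enumerate}
\end{lem}

\begin{proof}
(a): If $t\in\R$ and $U$ is uniform, then $t-\lfloor t+U\rfloor$ has mean zero and variance $\{t\}(1-\{t\})\leq|t|$. Suppose that $\nn{v_k}\leq2^{-k}$. Conditionally on $v_K,U_K,\dots,U_{k-1}$, the variables $w_k(g)_i$ are independent, with mean zero and variance at most $|v_k(g)_i|$. They are therefore orthogonal, and
\[\|w_k(g)_i\|_{L^2}^2\leq\|v_k(g)_i\|_{L^1}\leq2^{-k}.\]
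So $v_{k+1}$ is defined. Since $\|p_k\|_2^2=\Tr(p_k)$, \eqref{E:noise} gives $\nn{v_{k+1}}^2\leq2^{-k}2^{-k-2}=4^{-k-1}$.

(b): The same conditioning shows that the coordinates of $w_k$ are orthogonal to those of $w_l$ for $l<k$. Now apply \eqref{E:noise} to each term.

(c): The series converges by (b). Since $w_k(1-p_k)=v_k-z_k-v_{k+1}$, we have
\[v_K-\sum_{k=K}^Lw_k(1-p_k)=\sum_{k=K}^Lz_k+v_{L+1}.\]
The sum on the right is integer-valued, and $\nn{v_{L+1}}\to0$.
\end{proof}

Suppose that $v_K$ is an equivariant function on a probability measure-preserving action $Z$. The variables $(U_k)_k$ together form a copy of $B$. Rounding, finitely supported convolution and $L^2$ limits all preserve almost sure equivariance. Hence every random function in Lemma \ref{L:round} is then an equivariant function on $Z\times B$.

The projections will be spectral cutoffs, chosen as follows.

\begin{lem}\label{L:cut}
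Let $\mu$ be a finite measure on $[0,\infty)$. Put $F(t)=\mu([0,t])$ and $J=\int_0^\infty F(t)^2t^{-3}\,dt$.
\begin{enumerate}[(a)]
\item We have $J\leq\left(\int t^{-1}\,d\mu\right)^2$.
\item Suppose that $J<\infty$, and let $E_k=\{t\geq0:F(t)\leq2^{-k-2}\}$. Then $E_k$ is a neighborhood of $0$ in $[0,\infty)$, $\mu(E_k)\leq2^{-k-2}$, and
\[\sum_{k\geq0}2^{-k}\int_{E_k^c}t^{-2}\,d\mu(t)\leq16J.\]
\end{enumerate}
\end{lem}

\begin{proof}
(a): Let $I=\int t^{-1}\,d\mu=\int_0^\infty F(t)t^{-2}\,dt$. Then $F(t)\leq tI$, so $J\leq I^2$.

(b): Finiteness of $J$ forces $F(t)\to0$ as $t\to0$, and $E_k$ is an initial interval. This gives the first two assertions. A point $t$ lies outside $E_k$ only if $2^{-k}<4F(t)$, so the sum is at most
\[8\int F(t)t^{-2}\,d\mu(t)\leq8\iint\max(s,t)^{-2}\,d\mu(s)\,d\mu(t)=16J.\]
For the last equality, write $\max(s,t)^{-2}=\int_{\max(s,t)}^\infty2r^{-3}\,dr$.
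\end{proof}

\section{The main result on splitting}\label{S:split}

Fix $f\in M_{m,n}(\Z(G))$, and let $T=(\T^m)^G$ with its Haar measure. We solve the equation $sf^*=\theta$ equivariantly in $\theta\in T$. Splitting an extension by solving such a functional equation is an idea of Lind \cite{Lind}, who did this for $G=\Z$ by means of specification. Spectrally truncated inverses are used in \cite[Proposition 4.3]{HayesMax}.

\begin{prop}\label{P:section}
\leavevmode
\begin{enumerate}[(i)]
\item If $\mu_f(\{0\})=0$, then there are equivariant measurable maps $S_k\colon T\to(\T^n)^G$ with $S_k(\theta)f^*\to\theta$ in measure.
\item If \eqref{E:hyp} holds, then there is an equivariant measurable map $S\colon T\times B\to(\T^n)^G$ with $S(\theta,b)f^*=\theta$ almost surely.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h=(ff^*)^{1/2}$. Given a Borel neighborhood $E$ of $0$ in $[0,\infty)$, the function $\varphi_E(t)=t^{-2}1_{E^c}(t)$ is bounded. Put $p_E=1_E(h)$ and $\xi_E=\varphi_E(h)f$. These are real matrices over $L(G)$, and
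\[\Tr(p_E)=\mu_f(E),\qquad \xi_Ef^*=1-p_E,\qquad\|\xi_E\|_2^2=\int_{E^c}t^{-2}\,d\mu_f(t).\]
Let $v_0$ be the lift of $\theta$ with coordinates in $[-1/2,1/2)$. These coordinates are independent with mean zero, so $v_0$ is a noise of level $1$.

(i): Take $E=[0,1/k]$ and $S_k=q(v_0\xi_E)$. By \eqref{E:noise}, $S_kf^*=\theta-q(v_0p_E)$ and $\nn{v_0p_E}^2\leq\mu_f([0,1/k])\to0$.

(ii): Take the sets $E_k$ of Lemma \ref{L:cut} for $\mu_f$, and apply Lemma \ref{L:round} with $K=0$ and $p_k=p_{E_k}$. The series $s=\sum_kw_k\xi_{E_k}$ converges by part (b) of each lemma. By \eqref{E:noise}, $sf^*=\sum_kw_k(1-p_k)$. This is congruent to $v_0$ modulo $1$ by Lemma \ref{L:round} (c), so we may take $S=q(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:cut} (a), the first hypothesis in (ii) implies \eqref{E:hyp}. In turn, \eqref{E:hyp} implies $\mu_f(\{0\})=0$.

We begin by writing $X$ as a kernel. Let $Q=X/X_f$. Extend the characters $x\mapsto x(1)_j$ of $X_f$ to characters $\chi_j$ of $X$, and define $\phi\colon X\to(\T^n)^G$ by $\phi(x)(g)_j=\chi_j(g^{-1}x)$. This is a continuous, equivariant homomorphism which is the identity on $X_f$. So we may define a continuous, equivariant homomorphism
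\[\pi\colon X'=Q\times(\T^n)^G\to T,\qquad \pi(x+X_f,u)=(u-\phi(x))f^*.\]
The map $x\mapsto(x+X_f,\phi(x))$ embeds $X$ in $\ker\pi$. If $(x+X_f,u)\in\ker\pi$, then $y=u-\phi(x)$ lies in $X_f$, and $x+y$ is sent to $(x+X_f,u)$. We therefore identify $X$ with $\ker\pi$. The image of $\pi$ is closed, and has full measure by Proposition \ref{P:section} (i). So $\pi$ is onto, and $\pi_*m_{X'}=m_T$.

(i): Define $R_k\colon X'\to X'$ by $R_k(x')=x'-(0,S_k(\pi(x')))$, and let $\nu_k=(R_k)_*m_{X'}$. We have $R_k(x'+x)=R_k(x')+x$ for $x\in X$, so $\nu_k$ is invariant under translation by $X$. Also $\pi\circ R_k\to0$ in measure. Every weak$^*$ limit point of $(\nu_k)$ is thus carried by $X$ and invariant under translation by $X$. Hence $\nu_k\to m_X$, and $X\prec X'\cong Q\times B$.

Apply this to the preimage $X_1\leq X$ of $W(Q)$. We get $X_1\prec W(Q)\times B\prec B$, so $X_1\leq W(X)$. Conversely, the image of $W(X)$ in $Q$ is a factor of $W(X)$, and so it lies in $W(Q)$.

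(ii): Choose an invariant, conull, Borel set $\Omega\subseteq T\times B$ on which $S$ is Borel, equivariant, and satisfies $S(\theta,b)f^*=\theta$. The map
\[\Phi(x',b)=\bigl(x'-(0,S(\pi(x'),b)),\ \pi(x'),\ b\bigr)\]
is an equivariant Borel bijection from the conull set $\{(x',b):(\pi(x'),b)\in\Omega\}$ onto $X\times\Omega$. Its inverse sends $(x,\theta,b)$ to $(x+(0,S(\theta,b)),b)$.

The map $\Phi$ commutes with translation of the first coordinate by $X$. So the image measure is invariant under these translations, and its marginal on $T\times B$ is the given one. It is therefore the product measure, and
\[Q\times B\cong X'\times B\cong X\times T\times B\cong X\times B.\]
The last assertion holds because factors of Bernoulli shifts over infinite amenable groups are Bernoulli \cite{OW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:examples}]
(i): The action is expansive if and only if $f$ is invertible in $\ell^1(G)$ \cite{DS}. In that case $\mu_f$ vanishes near $0$.

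(ii): We compare $f$ with its real part, as is done for $\ell^2$ inverses in \cite{HayesHarm}. Write $f=M(1-x)$ with $M=f(1)$. Let $y=(x+x^*)/2$ and $h=M(1-y)\geq0$. The coefficients of $y$ are bounded in absolute value by the symmetric probability measure $\nu(g)=(|x(g)|+|x(g^{-1})|)/2$. Our assumption on the support makes the $\nu$-random walk transient, by Varopoulos's theorem \cite[Theorem 3.24]{Woess}. For $0<r<1$,
\[\Tr((1-ry)^{-1})=\sum_kr^k\Tr(y^k)\leq\sum_k\nu^{*k}(1)<\infty.\]
By Fatou's lemma, $\int t^{-1}\,d\mu_h<\infty$, where $\mu_h$ is the spectral measure of $h$.

A unit vector $\eta$ in the range of $1_{[0,t]}((ff^*)^{1/2})$ satisfies $\langle h\eta,\eta\rangle=\operatorname{Re}\langle f^*\eta,\eta\rangle\leq t$. So this range meets the range of $1_{(t,\infty)}(h)$ only in $0$. Taking traces gives $\mu_f([0,t])\leq\mu_h([0,t])$ for all $t$. Hence $\int t^{-1}\,d\mu_f<\infty$.
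\end{proof}

\section{Applications to homoclinic points and completely positive entropy}\label{S:homoclinic}

We use two results of Hayes.
\begin{itemize}
\item \cite[Lemma 2.2]{HayesMax}: Let $\mathcal P$ be a nonempty, weak$^*$ closed set of probability measures on $X$ which is closed under convolution and under $\nu\mapsto\nu^*$. Then there is a largest closed subgroup $Y$ with $m_Y\in\mathcal P$, and each $\nu\in\mathcal P$ is carried by a single coset of $Y$.
\item \cite[Corollary 4.8]{HayesMax}: If $G$ is sofic and $m_X$ is a weak$^*$ limit of Bernoulli factor measures on $X$, then $X$ has completely positive entropy in the presence, for every sofic approximation.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:homoclinic}]
(i): Apply the first result to the closure of the set of Bernoulli factor measures on $X$, and call the resulting subgroup $\Fac(X)$. It is invariant because its Haar measure is. Choose Bernoulli factor measures $\nu_l\to m_{\Fac(X)}$. Then the $\nu_l*\nu_l^*$ are Bernoulli factor measures which are carried by $\Fac(X)$ and converge to its Haar measure. This proves the first assertion. If every Bernoulli factor measure is carried by a coset of a closed subgroup $Y$, then each $\nu_l*\nu_l^*$ is carried by $Y$. Hence $\Fac(X)\leq Y$, which proves the second.

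(ii): Clearly $\Fac(X)\leq W(X)$. Let $x\in\Delta^A(X)$. We must show that $x\in\Fac(X)$. List the characters of $X$ as $(\chi_j)_{j\geq1}$, and use the coordinates $u\mapsto\chi_j(g^{-1}u)$ to embed $X$ in $(\T^\N)^G$. Then $x=(q(\xi^j))_{j\geq1}$ for some real $\xi^j\in A(G)=L^1(L(G),\Tr)$.

\emph{Step 1: cutoffs.} Fix $j$. Restrict the spectral measure of $h_j=(\xi^j(\xi^j)^*)^{1/2}$ to $(0,\infty)$, and let $\mu$ be its image under $s\mapsto1/s$. Then $\int t^{-1}\,d\mu=\Tr(h_j)<\infty$. Take $E_k$ as in Lemma \ref{L:cut}, and let $p_k^j$ be the spectral projection of $h_j$ for $\{s>0:1/s\in E_k\}$. Then $(1-p_k^j)\xi^j$ is bounded, and
\[\Tr(p_k^j)\leq2^{-k-2},\qquad\sum_k2^{-k}\|(1-p_k^j)\xi^j\|_2^2<\infty.\]
Set $p_k=\bigvee_{j\geq1}p^j_{k+j}$ and $\xi_k^j=(1-p_k)\xi^j$. Then $\Tr(p_k)\leq2^{-k-2}$ and $\|\xi_k^j\|_2\leq\|(1-p_{k+j}^j)\xi^j\|_2$. Consequently
\begin{equation}\label{E:tail}
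\sum_k2^{-k}\|\xi_k^j\|_2^2<\infty\quad\text{for every }j.
\end{equation}
Since $\Tr(p_k)\to0$, we also have $\xi_k^j\to\xi^j$ in $L^1(L(G),\Tr)$, and hence pointwise on $G$.

\emph{Step 2: a Bernoulli factor measure on $X$.} Fix $K$. Let $(\omega(g))_{g\in G}$ be independent, equal to each of $1$ and $-1$ with probability $2^{-K-3}$, and equal to $0$ otherwise. This is a noise of level $2^{-K-2}$. So $v_{K+1}=\omega p_K$ satisfies $\nn{v_{K+1}}\leq2^{-K-2}$. Apply Lemma \ref{L:round} starting from the index $K+1$, and use \eqref{E:tail} to define
\[y^j=\omega\xi_K^j+\sum_{k>K}w_k\xi_k^j.\]
Then $q(y)=(q(y^j))_j$ is an equivariant function on a Bernoulli shift.

Let $\alpha=(\alpha_j)_j\in\bigoplus_j\Z(G)$ annihilate $X$. The function $c=\sum_j\xi^j\alpha_j^*$ is integer-valued, because all translates of $x$ lie in $X$. It also lies in $c_0(G)$, so $c\in\Z(G)$. Multiplying in $L^1(L(G),\Tr)$ gives $\sum_j\xi^j_k\alpha_j^*=(1-p_k)c$. Therefore
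\[\sum_jy^j\alpha_j^*=\Bigl(\omega-v_{K+1}+\sum_{k>K}w_k(1-p_k)\Bigr)c,\]
which is integer-valued by Lemma \ref{L:round} (c). There are only countably many $\alpha$, so $q(y)\in X$ almost surely. Thus the law $\nu_K$ of $q(y)$ is a Bernoulli factor measure on $X$. In particular it is carried by one coset of $\Fac(X)$.

\emph{Step 3: recovering $x$.} For $e\in\{0,1\}$, let $\PP_e$ be the probability conditioned on $\omega(1)=e$, and let $\nn{\cdot}_e$ be the corresponding norm. Since $\PP_e$ has bounded density, all the $L^2$ limits above are also limits in $L^2(\PP_e)$. Under $\PP_e$ we have $\omega=e\delta_1+\omega'$, where $\omega'$ is a noise of level $2^{-K-2}$. The rounding variables keep their law and remain independent of $\omega$. Since $|p_K(g)|\leq\Tr(p_K)$,
\[\nn{v_{K+1}}_e\leq \Tr(p_K)+\nn{\omega'p_K}_e\leq2^{-K-1}.\]
Lemma \ref{L:round} assumes no invariance, so it applies under $\PP_e$ too. It gives
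\[\nn{y^j-e\xi_K^j}_e\leq2^{-K/2}\|\xi_K^j\|_2+\Bigl(\sum_{k>K}2^{-k}\|\xi_k^j\|_2^2\Bigr)^{1/2}.\]
By \eqref{E:tail}, the right side tends to $0$ as $K\to\infty$. So the laws $\nu_{K,e}$ of $q(y)$ under $\PP_e$ satisfy $\nu_{K,1}\to\delta_x$ and $\nu_{K,0}\to\delta_0$. Both are absolutely continuous with respect to $\nu_K$, so $\nu_{K,1}*\nu_{K,0}^*$ is carried by $\Fac(X)$. These measures converge to $\delta_x$. Hence $x\in\Fac(X)$.

(iii): By (ii), $\Fac(X)=W(X)=X$. Now apply the second result quoted above.
\end{proof}

The next example shows that Theorem \ref{T:homoclinic} reaches actions with no nonzero square summable homoclinic points.

\begin{prop}\label{P:strict}
Let $G$ be free on $a_1,\dots,a_5$, and let $f=6-\sum_i(a_i+a_i^{-1})$. Then $\int t^{-1}\,d\mu_f<\infty$ and $\Delta^A(X_f)$ is dense in $X_f\neq0$, but $\Delta^{(2)}(X_f)=0$.
\end{prop}

\begin{proof}
By \cite{Kesten}, the spectral measure of $6-f$ has density $5\sqrt{36-s^2}/(\pi(100-s^2))$ on $[-6,6]$. So $f=f^*$ has an inverse $\xi\in L^1(L(G),\Tr)$, and $q(\xi)\in\Delta^A(X_f)$. If $\alpha\in\Z(G)$ annihilates all translates of $q(\xi)$, then $\xi\alpha^*\in\Z^G\cap c_0(G)=\Z(G)$, and so $\alpha\in\Z(G)f$. Thus $\Delta^A(X_f)$ is dense. The constant function $1/2$ lies in $X_f$.

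Now suppose that $y\in\ell^2(G,\R)$ and $q(y)\in X_f$. Then $yf$ is integer-valued, and hence supported in a ball around the root $1$ of the Cayley tree. Fix $g$ outside this ball. Let $\sigma_j$ be the sum of $y$ over the $9^j$ descendants of $g$ at distance $j$. Summing the equation $yf=0$ over these descendants gives $6\sigma_j=\sigma_{j+1}+9\sigma_{j-1}$ for $j\geq1$. So $\sigma_j=(\beta+\beta'j)3^j$ for some constants $\beta,\beta'$. The Cauchy--Schwarz inequality gives $\sigma_j=o(3^j)$, and therefore $y(g)=\sigma_0=0$.

Thus $y$ is finitely supported. If $q(y)\neq0$, choose $g$ of maximal length with $y(g)\notin\Z$. At a child of $g$, the value of $yf$ is congruent to $-y(g)$ modulo $1$. This is a contradiction.
\end{proof}

We now show that the exponents in our results are optimal. That zero entropy is compatible with nonzero homoclinic points goes back to Lind and Schmidt \cite{LSHom}. Part (ii) below is a quantitative form of this phenomenon.

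\begin{prop}\label{P:sharp}
\leavevmode
\begin{enumerate}[(i)]
\item Let $a\in G$ have infinite order, and let $f=N(1-a)$ with $N\geq1$. Then $\mu_f([0,t])\leq t/(2N)$ for all $t$, and $X_f$ is not mixing.
\item For each $p>2$, some finitely generated free abelian group has a nontrivial algebraic action with zero entropy and dense $p$-summable homoclinic group.
\end{enumerate}
\end{prop}

\begin{proof}
(i): For $t\leq2N$ we have $\mu_f([0,t])=\frac2\pi\arcsin\frac t{2N}\leq \frac{t}{2N}$. The character $x\mapsto Nx(1)$ of $X_f$ is fixed by $a$. It is nontrivial because $X_f$ contains the constants.

(ii): Choose $d\geq2$ with $p(d-1)>2d$, and let $h(u)=2d-1-\sum_{i=1}^d(u_i+u_i^{-1})$. Its zero set on the torus is $\{\theta:\sum_i(1-\cos\theta_i)=1/2\}$. On this set every $\cos\theta_i$ is at least $1/2$, so the defining function has nonzero gradient and positive definite Hessian. The set is thus a compact, symmetric hypersurface with nonvanishing Gaussian curvature. The Fourier coefficients of its normalized surface measure $\sigma$ are real and are $O(|k|^{-(d-1)/2})$ \cite[Chapter VIII, \S3]{Stein}.

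Hence $\xi=\frac12\widehat\sigma\otimes\widehat\sigma$ lies in $\ell^p(\Z^{d}\times\Z^d)$. Let $X$ be the closed, invariant subgroup generated by $q(\xi)\neq0$. Its $p$-summable homoclinic group is dense. Its dual is a cyclic module annihilated by the polynomials $h(u)$ and $h(u')$ in the two sets of variables. These are coprime, so the entropy is zero by \cite{LSW}.
\end{proof}

\section{On the limits of the max-min theorem}\label{S:limits}

The first example is an infinite concatenation of polynomial codes of Reed--Solomon type. Meyerovitch \cite{Mey} used linear constraints at every scale of a direct sum of finite groups for a different purpose, namely to obtain positive entropy without homoclinic points. We pass to larger groups by coinduction, as in \cite{DGRS}.

\begin{proof}[Proof of Theorem \ref{T:limits} (i)]
For $k\geq1$ let $V_k$ be the field with $q_k=p^{2^k}$ elements. Set
\[H=\bigoplus_{k\geq1}V_k\cong\bigoplus_\N\Z/p\Z,\qquad H_k=\bigoplus_{j<k}V_j.\]
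Fix additive isomorphisms $V_{k+1}\cong V_k^2$. For $v\in V_{k+1}$ corresponding to $(a,b)$, define $L_v\colon V_k\to V_k$ by $L_v(t)=at^p+bt$. This expression is additive in $t$ and in $v$. If $v\neq0$, then $L_v$ takes each value at most $p<q_k$ times.

Let $X_H$ be the group of sequences $x=(x_k)_{k\geq1}$ of functions $x_k\colon H\to V_k$ such that $x_k$ is constant on cosets of $H_k$ and
\begin{equation}\label{E:code}
x_k(h+t)-x_k(h)=L_{x_{k+1}(h)}(t)\qquad\text{for }h\in H,\ t\in V_k.
\end{equation}
This is a compact group on which $H$ acts by shifts. By \eqref{E:code}, $x_k$ determines $x_{k+1}$. So $x\mapsto x_1$ identifies $X_H$ with a closed, invariant subgroup of $V_1^H$.

\emph{Claim 1. The points with $x_1$ finitely supported are dense.} Given $x\in X_H$ and $k$, let $P\colon H\to H_k$ be the coordinate projection. Put $y_j=(x_j\circ P)1_{H_{k+1}}$ for $j\leq k$, and $y_j=0$ for $j>k$. At levels $j<k$, the sequence $y$ inherits \eqref{E:code} from $x$. At levels $j\geq k$ both sides of \eqref{E:code} vanish. So $y\in X_H$. The function $y_1$ is finitely supported and agrees with $x_1$ on $H_k$.

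\emph{Claim 2. Under Haar measure, $x_k(0)$ is uniform on $V_k$.} It is enough to show that the homomorphism $x\mapsto x_k(0)$ is onto. Given $v\in V_k$, let $x_k\equiv v$ and $x_j=0$ for $j>k$. For $j=k-1,\dots,1$, define $x_j(h)=L_{x_{j+1}(h)}(h_j)$, where $h_j$ is the $V_j$ coordinate of $h$. Then $x\in X_H$.

\emph{Claim 3. If $x_k(0)\neq0$, then $x_1$ is nonzero on a proportion at least $c=\prod_{j\geq1}(1-p/q_j)>0$ of $H_k$.} Indeed, if $x_{j+1}(h)\neq0$, then \eqref{E:code} shows that $x_j$ vanishes at no more than $p$ points of $h+V_j$. Apply this successively for $j=k-1,\dots,1$.

Suppose now that $\Theta\colon[0,1]^H\to X_H$ is equivariant and has Haar law. Let $b$ have independent uniform coordinates. Let $b'$ agree with $b$ on $H_k$ and be independently resampled elsewhere. Put $x=\Theta(b)$ and $x'=\Theta(b')$. Approximating $x_1(0)$ by functions of finitely many coordinates shows that
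\[\varepsilon_k=\PP(x_1(0)\neq x_1'(0))\to0.\]
The law of $(b,b')$ is $H_k$-invariant, so $\varepsilon_k$ is also the expected proportion of $H_k$ on which $x_1$ and $x_1'$ differ. Claim 3, applied to $x-x'$, gives
\[\PP(x_k(0)\neq x'_k(0))\leq\eta_k:=\varepsilon_k/c.\]
By Fubini's theorem we may fix the resampled coordinates and obtain a function $\psi_0$ of $b|_{H_k}$ with $\PP(x_k(0)\neq\psi_0)\leq\eta_k$. Translating, for each $h$ we obtain a function $\psi_h$ of $b|_{h+H_k}$ with $\PP(x_k(h)\neq\psi_h)\leq\eta_k$.

Choose $s,t\in V_k$ such that $s$, $t$ and $s+t$ are nonzero. By \eqref{E:code}, $x_k(0)=x_k(s)+x_k(t)-x_k(s+t)$. So $\psi'=\psi_s+\psi_t-\psi_{s+t}$ equals $\psi_0$ with probability at least $1-4\eta_k$. But $\psi'$ is independent of $\psi_0$. By Claim 2,
\[1-4\eta_k\leq\PP(\psi_0=\psi')\leq\max_v\PP(\psi_0=v)\leq q_k^{-1}+\eta_k.\]
This is impossible for large $k$. So $X_H$ is not a factor of a Bernoulli shift over $H$.

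For $G\geq H$, let $V=V_1$ and
\[X=\{x\in V^G:(g^{-1}x)|_H\in X_H\text{ for all }g\in G\}.\]
This is a product of copies of $X_H$ indexed by $G/H$, so its finitely supported points are dense. Restriction $X\to X_H$ is a factor map for $H$, and a Bernoulli shift over $G$ restricts to a Bernoulli shift over $H$. So $X$ is not a factor of a Bernoulli shift.

The closed, invariant subgroup generated by a finitely supported $y\in X$ is the image of $(\Z/p\Z)^G$ under convolution with $y$. It is thus a factor of a Bernoulli shift. A largest subgroup with this property would contain every such $y$, and so would equal $X$. Hence there is none. Finally, if $G$ is sofic, then a totally disconnected abelian algebraic action with dense homoclinic group has completely positive entropy \cite[Corollary 1.4]{HayesMax}.
\end{proof}

The second example is a group of cocycles. Algebraic actions of this kind were studied by Gaboriau and Seward \cite{GS}. The proof plays property (T) against a deformation of the Bernoulli shift, following Popa and Sasyk \cite{PS}. See \cite{Austin} for a related argument about sofic models.

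\begin{proof}[Proof of Theorem \ref{T:limits} (ii)]
Let $\Gamma$ be an infinite, torsion-free hyperbolic group with property (T), for example a torsion-free cocompact lattice in $\operatorname{Sp}(2,1)$. Let $E$ be a maximal cyclic subgroup, let $E_l\leq E$ have index $l$, and let $N$ be the normal closure of $E_l$. For suitable large $l$, the quotient $G=\Gamma/N$ is infinite \cite{Olsh}, and $N$ is the free product of the groups $tE_lt^{-1}$, where $t$ runs over some left transversal of $EN$ in $\Gamma$ \cite{Sun}.

It follows that $N/[N,N]\cong\Z[G/C]$ as a $G$-module, where $C=EN/N$ is finite. Writing $\F_2=\Z/2\Z$, we get
\[\Hom(N,\F_2)\cong\F_2^{G/C}.\]
Summation over the cosets $gC$ exhibits this as a nontrivial factor of the Bernoulli shift $\F_2^G$.

Let $\Gamma$ act on all $G$-spaces through the quotient map. Let $X\leq(\F_2^\Gamma)^G$ be the group of functions $c\colon G\times\Gamma\to\F_2$ such that
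\[c(g,\gamma\gamma')=c(g,\gamma)+c(g\gamma,\gamma'),\]
with $G$ acting by the shift in the first variable. Let $Y\leq X$ consist of the functions $c(g,\gamma)=u(g\gamma)-u(g)$ with $u\in\F_2^G$. Then $Y$ is a factor of a Bernoulli shift, so $Y\leq W(X)$.

Define $\rho\colon X\to\Hom(N,\F_2)$ by $\rho(c)=c(1,\cdot)|_N$. It is equivariant, because $c(1,\gamma\kappa\gamma^{-1})=c(\gamma N,\kappa)$ for $\kappa\in N$. It vanishes on $Y$. If $\rho(c)=0$, then $u(\gamma N)=c(1,\gamma)$ is well defined and shows that $c\in Y$. Given $\chi\in\Hom(N,\F_2)$ and a section $\sigma\colon G\to\Gamma$ with $\sigma(1)=1$, the function $c(g,\gamma)=\chi(\sigma(g)\gamma\sigma(g\gamma)^{-1})$ lies in $X$ and has $\rho(c)=\chi$. Thus $X/Y\cong\Hom(N,\F_2)$, and it remains to prove that $\rho$ vanishes on $W(X)$.

Let $\Omega=B^3$, let $S$ be a finite generating set of $\Gamma$, and fix a nonprincipal ultrafilter $\mathcal U$ on $\N$. For a function $u$ on $\Omega$, write $\gamma u=u\circ\gamma^{-1}$. For a family $e=(e_\gamma)_{\gamma\in\Gamma}$ of measurable functions $\Omega\to\F_2$, put
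\[D(e)=\inf_u\sum_{s\in S}\PP(e_s\neq su-u),\]
where $u$ ranges over measurable functions $\Omega\to\F_2$. Call a sequence $(e^n)_n$ of such families an \emph{asymptotic cocycle} if $\PP(e^n_{\gamma\gamma'}\neq e^n_\gamma+\gamma e^n_{\gamma'})\to0$ for all $\gamma,\gamma'$.

\emph{Claim. There is an $\varepsilon>0$ such that every asymptotic cocycle with $D(e^n)\leq\varepsilon$ for all $n$ satisfies}
\[\lim_{\mathcal U}D(e^n)=0,\qquad\lim_{\mathcal U}\PP(e^n_\kappa\neq0)=0\quad\text{for all }\kappa\in N.\]
Subtracting a coboundary $(\gamma u-u)_\gamma$ from $e^n$ changes neither quantity. We may thus assume that $\PP(e^n_s\neq0)\leq2\varepsilon$ for $s\in S$. On the ultrapower $\Omega_{\mathcal U}$ the sequence defines an exact cocycle $e$. So $U_\gamma F=(-1)^{e_\gamma}\gamma F$ is an orthogonal representation of $\Gamma$ on $L^2(\Omega_{\mathcal U},\R)$, and $\|U_s1-1\|_2^2\leq8\varepsilon$ for $s\in S$.

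If $\varepsilon$ is small enough, property (T) provides a nonzero invariant vector $F$. Ergodic actions of property (T) groups are strongly ergodic \cite{Schmidt}, so $\Omega_{\mathcal U}$ is ergodic and $|F|$ is constant. After scaling, $F=(-1)^u$, and then $e_\gamma=\gamma u-u$ for all $\gamma$. In particular $e_\kappa=0$ for $\kappa\in N$. Representing $u$ by a sequence of functions on $\Omega$ proves the claim.

Since $W(X)\prec B$, there are equivariant maps $c_n\colon B\to(\F_2^\Gamma)^G$ whose laws converge to $m_{W(X)}$. For $(b,b',r)\in\Omega$ and $t\in[0,1]$, let $b^t(g)=b'(g)$ if $r(g)\leq t$, and $b^t(g)=b(g)$ otherwise. Each $b^t$ has the same law as $b$. Define
\[e^{n,t}_\gamma=c_n(b^t)(1,\gamma)-c_n(b)(1,\gamma).\]
Then $(e^{n,t_n})_n$ is an asymptotic cocycle for any choice of times $t_n$.

For fixed $n$, approximation by functions of finitely many coordinates shows that $t\mapsto e^{n,t}_\gamma$ is continuous in measure. So $t\mapsto D(e^{n,t})$ is continuous, and it vanishes at $0$. Let $t_n=1$ if $D(e^{n,1})\leq\varepsilon$. Otherwise choose $t_n$ with $D(e^{n,t_n})=\varepsilon$. The first conclusion of the claim shows that $t_n=1$ for $\mathcal U$-almost every $n$. The second then gives $\lim_{\mathcal U}\PP(e^{n,1}_\kappa\neq0)=0$ for every $\kappa\in N$.

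Finally, $b^1=b'$ is independent of $b$, so the law of $c_n(b^1)-c_n(b)$ converges to $m_{W(X)}*m_{W(X)}^*=m_{W(X)}$. Hence $c(1,\kappa)=0$ for all $c\in W(X)$ and $\kappa\in N$. Therefore $W(X)=Y$.
\end{proof}

\end{document}
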